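\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\def\fra{\mathfrak{a}}
\def\frb{\mathfrak{b}}
\def\frm{\mathfrak{m}}
\def\frn{\mathfrak{n}}
\def\frp{\mathfrak{p}}
\def\cA{\mathcal{A}}
\def\cO{\mathcal{O}}
\def\Z{{\mathbf Z}}
\def\Q{{\mathbf Q}}
\def\R{{\mathbf R}}
\def\Ca{\mathsf{C}}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dlog}{dlog}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\title[Log canonical thresholds in mixed characteristic]{Shokurov's ACC Conjecture on regular schemes of mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

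\begin{abstract}
We prove that log canonical thresholds on regular local rings of fixed dimension are rational and satisfy the ascending chain condition. The rings may have mixed characteristic, and neither the residue characteristic nor the ramification is restricted. We only assume that the residue field is finitely generated over a perfect field. Outside characteristic zero, resolution of singularities is used only for surfaces.
\end{abstract}

\maketitle

\section{Introduction}

Let $(R,\frm)$ be a regular local ring. We assume throughout that its residue field is finitely generated over a perfect field. This covers the local rings of regular schemes of finite type over $\Z$, over $\Z_p$, or over a perfect field, and also their completions. An \emph{$\R$-ideal} is a formal product $\fra=\fra_1^{c_1}\cdots\fra_r^{c_r}$ of proper nonzero ideals with positive real exponents. For a valuation $v$ we put $v(\fra)=\sum c_lv(\fra_l)$. The \emph{log canonical threshold} of $\fra$ is
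$$\lct(\fra)=\inf_v\frac{A(v)}{v(\fra)},$$
where $v$ runs over the divisorial valuations centered at $\frm$ and $A(v)$ is the log discrepancy. Without a log resolution it is not clear that the threshold of an ideal is a rational number.

Shokurov \cite{Sho} conjectured that in a fixed dimension there is no strictly increasing infinite sequence of thresholds. In characteristic zero this was proved for smooth and locally complete intersection varieties by de Fernex, Ein and Musta\c{t}\u{a} \cite{dFEM1}, following \cite{dFM,Kol}, and in general by Hacon, M\textsuperscript{c}Kernan and Xu \cite{HMX}. In positive characteristic there is a theorem for threefolds \cite{Bir}, and an analogue for $F$-pure thresholds \cite{Sato}. Resolution of singularities over perfect fields of positive characteristic has recently been announced, see \cite{PS,Tian}. We do not use these announcements.

Our goal is to prove the conjecture for regular schemes of mixed characteristic. The proof handles all positive residue characteristics at once, so that they can be put in a single set.

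\begin{theorem}\label{main}
For every $n$ and every set $I\subset\R_{>0}$ satisfying the descending chain condition, the set
$$\{\lct(\fra)\mid R\text{ regular},\ \dim R=n,\ \fra\text{ an $\R$-ideal with exponents in }I\}$$
satisfies the ascending chain condition. Here $R$ ranges over rings of all characteristics, equal or mixed.
\end{theorem}

If $\frb$ is an ideal with $\frb=R$ or $\lct(\frb)\geq1$, the \emph{mixed threshold} $\lct_\frb(\fra)$ of \cite{dFEM1} is the largest $c\geq0$ such that $A(v)\geq v(\frb)+c\,v(\fra)$ for all $v$.

\begin{corollary}\label{mixed}
The mixed thresholds of proper nonzero ideals on regular local rings of dimension $n$ satisfy the ascending chain condition.
\end{corollary}

\begin{theorem}\label{rational}
The log canonical threshold of an ideal in a regular local ring is rational, and so is every limit of such thresholds in a fixed dimension. The threshold of an $\frm$-primary ideal is computed by a divisorial valuation.
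\end{theorem}

In \cite{dFEM1}, Inversion of Adjunction leads from mixed thresholds to locally complete intersection varieties. We do not prove Inversion of Adjunction in mixed characteristic, and we claim no ascending chain condition on singular ambient schemes.

Instead of generic limits, we study the graded ring of a single valuation. We look for a large gap among the degrees in which its transcendence degree increases. The generic fiber over the part below the gap is then bounded. The Cartier operator gives a direction, tangent to this fiber, in which the valuation can be moved at almost no cost, and an integrality statement turns ``almost no cost'' into ``no cost''.

The integrality statement is Theorem~\ref{poly}, which is our substitute for a log resolution. It implies that if the weight function of Musta\c{t}\u{a} and Nicaise \cite{MN}, attached to a top form over a discretely valued field, is bounded below on divisorial valuations, then it attains its infimum at one of them, and the minimum has bounded denominator. It is proved by a similar gap argument and induction on dimension.

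Several ideas come from earlier work. The lifting of forms in Lemma~\ref{lift} rests on the theorems of Hochster--Huneke \cite{HH} and Bhatt \cite{Bha}, and is a version of the adjunction arguments in \cite{MSTWW,BMP}. The description of log discrepancies by Jacobians and by the Cartier operator is in the spirit of Temkin \cite{Tem} and Canton \cite{Can}. We also use MacLane's key polynomials \cite{Mac} and the classical construction of points of the Shilov boundary.

\section{Generalities on log discrepancies}

A \emph{divisorial valuation of} a regular local ring $R$ of dimension $n$ is a real valuation $v$ dominating $R$, with residual transcendence degree $n-1$. By \cite{Abh}, the sequence of quadratic transforms $(R_i,\frm_i)$ along $v$ ends with $R_s=\cO_v$, and
\begin{equation}\label{quad}
A(v)=\sum_{i<s}(\dim R_i-1)v(\frm_i)+v(\frm_s).
\end{equation}
These notions are unchanged by completion. Since orders of strict transforms do not increase,
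\begin{equation}\label{izumi}
v(h)\leq\ord_\frm(h)\,A(v)\quad\text{for }0\neq h\in R.
\end{equation}

If $R$ is complete of residue characteristic $p>0$, then $R$ is isomorphic to
$$R_f=O[[x_1,\dots,x_n]]/(p-f),$$
where $O$ is a Cohen ring and $f\in(x_1,\dots,x_n)$.

\begin{lemma}\label{transfer}
Let $v$ be a divisorial valuation of $R_f$, let $\rho\geq A(v)$, and suppose that $v(f-f')>2\rho$. Then $R_{f'}$ has a divisorial valuation $v'$ with $A(v')=A(v)$ and $v'(f-f')=v(f-f')$, such that $v'(h)=v(h)$ for every $h\in O[[x]]$ for which one of the two values is at most $\rho$.
\end{lemma}

\begin{proof}
Write the quadratic transforms along $v$ as $R_i=S_i/(y_i)$, where the $S_i$ are quadratic transforms of $S_0=O[[x]]$, $y_0=p-f$, and $y_{i+1}=y_i/t_i$ with $t_i$ an equation of the exceptional divisor. Let $t_s\in S_s$ lift a uniformizer of $R_s$. Put $y'_0=p-f'$ and $y'_{i+1}=y'_i/t_i$. By \eqref{quad}, $v(y_i')>\rho+v(t_i)$ for $i\leq s$. Hence the rings $S_i/(y_i')$ are quadratic transforms of $R_{f'}$, and the last one is a discrete valuation ring with uniformizer $t_s$. Let $v'$ be its valuation, with $v'(t_s)=v(t_s)$. The two valuation rings have the common quotient $S_s/(y_s,y_s')$, so $v'(y_s)=v(y_s')>\rho$, and $v$ and $v'$ agree up to $\rho$. In particular they agree on all $t_i$, which gives the remaining assertions.
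\end{proof}

By a \emph{base} we mean an excellent discrete valuation ring $O$, with uniformizer $\pi$ and fraction field $K_0$, whose residue field $k_0$ is finitely generated over a perfect field $k$ of characteristic $p>0$. Let $K/K_0$ be finitely generated. A real valuation $w$ of $K$ dominating $O$ is \emph{divisorial} if its residual transcendence degree equals the transcendence degree of $K/K_0$, and \emph{normalized} if $w(\pi)=1$. The ring $\cO_w$ of a divisorial valuation is essentially of finite type over $O$, hence is again a base. Restrictions to intermediate fields are divisorial.

Elements $x_1,\dots,x_j$ are \emph{Gauss} for $w$, over $K_0$, if $w(\sum a_\alpha x^\alpha)=\min w(a_\alpha x^\alpha)$ for all polynomials over $K_0$. Equivalently, their initial forms are algebraically independent over $\gr K_0$.

A \emph{form} is a nonzero element $\omega$ of the dualizing line $\omega_{K/K_0}$. Let $w(\omega)$ be its value with respect to a generator of $\omega_{\cO_w/O}$, and put
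$$A_\omega(w)=w(\omega)+w(\frm_w)-w(\pi).$$
Up to normalization this is the weight of \cite{MN}. It lies in the value group of $w$. We use three standard properties.
\begin{enumerate}
\item[(A1)] It is additive in towers of fields.
\item[(A2)] On $K_0(x_1,\dots,x_j)$ the form $\dlog x=\bigwedge dx_i/x_i$ satisfies $A_{\dlog x}(w)\geq0$, with equality if $x$ is Gauss.
\item[(A3)] If $K/K_0$ is finite, so that a form is a functional $\ell\in\Hom_{K_0}(K,K_0)$, then $A_\ell(w)=\min(w(\ell(h))-w(h))$, where $h\neq0$ runs over the factor $\widehat K_w$ of $K\otimes\widehat K_0$.
\end{enumerate}
Here (A2) is the discrepancy computation for a simple normal crossings pair, and (A3) follows from $\omega_{\widehat\cO_w/\widehat O}=\Hom(\widehat\cO_w,\widehat O)$.

We will often adjoin a variable $T$ to $K$ and replace $\omega$ by $\omega\wedge\dlog T$. By (A1) and (A2), a Gauss extension from $K$ to $K(T)$ preserves $A_\omega$, and restriction from $K(T)$ to $K$ does not increase it. If $T$ is Gauss over $K_0$, we get the same value by working over $K_0(T)$.

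For a function field $F/k$ of transcendence degree $m$, a nonzero $\eta\in\Omega^m_{F/k}$, and a divisorial valuation $u$ of $F/k$, we put $A_\eta(u)=u(\eta)+u(\frm_u)$. For an intermediate field $\kappa$ we identify $\omega_{F/\kappa}$ with $\Omega^m_{F/k}$ by choosing a top form on $\kappa$. If $u$ is trivial on $\kappa$ and $u(\xi)<0$, then $A_\eta(u)$ is the invariant of $\eta/\dlog\xi$ over the base $\kappa[1/\xi]_{(1/\xi)}$.

Suppose now that $w$ is divisorial on $K$, with residue field $F$ and a uniformizer $T$ such that $w(T)=1$. We write $\bar h\in F$ for the class of $h/T^{w(h)}$, and $\bar\omega$ for the residue of the logarithmic form $T^{-A_\omega(w)}\omega/\pi$. Valuations of $F$ are directions in which $w$ can be moved.

\begin{lemma}\label{move}
Let $u$ be a $\Q$-valued divisorial valuation of $F/k_0$. Fix finitely many elements $h\in K^*$, forms $\omega$, and intermediate fields $K'$ containing $T$, with residue fields $F'$. For every small rational $t>0$ there is a divisorial valuation $w_t$ of $K$ such that:
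\begin{enumerate}
\item[i)] $w_t(h)=w(h)+tu(\bar h)$ and $A_\omega(w_t)=A_\omega(w)+tA_{\bar\omega}(u)$.
\item[ii)] The value group of $w_t$ on $K'$ is $\Z+tu(F'^*)$.
\item[iii)] If $u$ is trivial on $F'$, then $w_t=w$ on $K'$, and each $h$ with $u(\bar h)\neq0$ is Gauss for $w_t$ over $K'$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $u$ has value group $\Z$. Choose a model on which $w$ is a divisor and the composite of $w$ and $u$ has a center of codimension two. Localize and apply resolution of excellent surfaces \cite{Lip}. We get a regular local ring $S$ with parameters $y_1,y_2$, such that $w=\ord_{y_1}$ and $u=\ord_{y_2}$ on $S/(y_1)$. We may assume that $T$, $\pi$, the elements $h$ and the forms $\omega$ are monomials up to units, and that $S$ dominates the analogous ring $S'$ for each $K'$, whose parameters are monomials too. When $u$ is trivial on $F'$, we take for $S'$ the valuation ring of $w|_{K'}$.

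If $T$ is a unit times $y_1y_2^b$, let $w_t$ be the monomial valuation with weights $(1-bt,t)$. Assertion i) follows by adjunction. Every element of $S'$ is a finite sum of distinct monomials with unit coefficients, and these remain distinct monomials in $S$. Since the value of such a sum is the least value of a term, we get ii). The same observation, applied to polynomials in $h$ over $K'$, gives iii).
\end{proof}

\begin{remark}
When $R$ is excellent, the same construction approximates a divisor with non-closed center by divisors centered at $\frm$. Thus $\lct(\fra)$ is also the infimum over all divisors over $\operatorname{Spec}R$.
\end{remark}

A \emph{datum} is a finitely generated extension $K/K_0$ with forms $\omega_1,\dots,\omega_r$. We say that it has \emph{degree at most $d$} if the following hold. We have $r\leq d$, and $K$ is the function field of an integral subscheme of ${\mathbf A}^s_{K_0}$, $s\leq d$, whose ideal is generated in degree at most $d$. Each $\omega_l$ is an element of degree at most $d$ (that is, a quotient of polynomials of degree at most $d$) times the Poincar\'e residue defined by some of these generators.

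Bounds will never depend on the field. The classical bounds for ideal membership, elimination and minimal primes \cite{vdDS} give the following facts.
\begin{enumerate}
\item[(B1)] If $x$ is a transcendence basis of bounded degree in a bounded datum, then $K$ has a basis $e_1=1,\dots,e_D$ over $K_0(x)$, of bounded size and degree, whose structure constants are polynomials of bounded degree. Elements of bounded degree, and the functionals $\omega_l/dx$, have coordinates of bounded degree.
\item[(B2)] Boundedness is preserved by adjoining boundedly many variables, and by replacing $K_0$ with $K_0(x_1,\dots,x_i)$.
\item[(B3)] Suppose that $K$ is generated over $K_0(x)$ by boundedly many elements, each satisfying together with $x$ a polynomial relation of bounded degree. Then they give a bounded presentation of $K$, in which every element satisfying such a relation has bounded degree.
\end{enumerate}

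\section{The Cartier operator on filtered domains}

We write $\Ca$ for the Cartier operator on top forms, $q=p^e$, and $dh=dh_1\wedge\dots\wedge dh_m$. If $h$ is a separating transcendence basis over $k$ and $0\neq c\in k[h]$, then for $e\gg0$ there are $\alpha\in\{0,\dots,q-1\}^m$ and $c_0\in k$ with
\begin{equation}\label{split}
dh=\Ca^e(c_0h^\alpha c\,dh).
\end{equation}
Indeed, it suffices that $h^\alpha$ times a monomial of $c$ be $(h_1\cdots h_m)^{q-1}$.

\begin{lemma}\label{lift}
Let $\cA$ be a normal domain, flat and essentially of finite type over a base $O$. Let $\frp\ni\pi$ be a prime of height one, let $T\in\frp$ be a uniformizer at $\frp$, and put $D=\cA/\frp$. Then every top form $\Ca^e(h_0\,dh)$ with $h_0,\dots,h_m\in D$ is the residue along $\frp$ of an element of $T^{-1}\omega_{\cA/O}$.
\end{lemma}

\begin{proof}
Let $\tau$ be the $D$-module generated by these forms. By \eqref{split}, it is contained in every nonzero $\Ca$-stable $D$-module of top forms. In particular it lies in the image of the trace $\omega_{D'}\to\omega_D$ for every finite extension of domains $D\subset D'$.

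We must show that $\tau\subset\omega_D\subset\omega_{\cA/(T)}$ lies in the image of $\omega_\cA$. Localize at a maximal ideal $\frn\supset\frp$, of height $s$. By local duality we need $\tau$ to annihilate the image of $H^{s-1}_\frn(\cA)\to H^{s-1}_\frn(D)$. For an excellent normal local domain of dimension $s$ and residue characteristic $p$, the absolute integral closure satisfies $H^i_\frn(\cA^+)=0$ for $i<s$, by \cite{HH} and \cite[Theorem~5.1]{Bha}. Thus each class in our image dies in some $H^{s-1}_\frn(D')$. It is therefore annihilated by the image of the trace, and hence by $\tau$.
\end{proof}

For the rest of this section, $F/k$ is a function field of transcendence degree $m$ and $\eta$ is a nonzero top form. We put $\{h\}=dh/\eta$ for $h\in F^m$.

\begin{lemma}\label{approx}
Let $u_0$ be a nontrivial real valuation of $F$, trivial on a subfield $\kappa\supset k$. Suppose that $\sum u_0(h_i)-u_0(\{h\})\leq a$ whenever $dh\neq0$. Then for every $\epsilon>0$ there are $\Q$-valued divisorial valuations $u$, trivial on $\kappa$ and arbitrarily close to $u_0$ on a given finite set, with $A_\eta(u)\leq a+\epsilon$.
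\end{lemma}

\begin{proof}
Choose $z\in F^m$ for which the left side of the hypothesis is within $\epsilon'$ of its supremum. Replacing $z_i$ by $h$ shows that the operator $z_i\partial/\partial z_i$ lowers $u_0$ by at most $\epsilon'$. The projectors of $F=\bigoplus F^pz^\alpha$ are polynomials of degree $m(p-1)$ in these operators. By iteration, the projectors of $F=\bigoplus F^qz^\alpha$ lower $u_0$ by at most $m(q-1)\epsilon'$.

Let $\iota\colon F\to F[[Y_1,\dots,Y_m]]$ be the Taylor embedding, with $z_i\mapsto z_i(1+Y_i)$. For $q>|\gamma|$, the coefficient of $Y^\gamma$ acts on $F^qz^\alpha$ as multiplication by $\binom{\alpha}{\gamma}$. So this coefficient lowers $u_0$ by at most $mp|\gamma|\epsilon'$. Give each $Y_i$ a rational weight $\rho$ with $mp\epsilon'<\rho<2mp\epsilon'$. Then for every $\zeta\in F^*$
\begin{equation}\label{taylor}
\text{$\iota(\zeta)$ converges, and $\iota(\zeta)/\zeta-1$ has positive Gauss value.}
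\end{equation}

For fixed $\zeta$, this persists for all valuations close to $u_0$ on a suitable finite set. Indeed, let $G(z,X)$ be a separable polynomial equation of $\zeta$, let $\zeta_Q$ be the truncation of $\iota(\zeta)$ at order $Q$, and write
$$\frac{G(z(1+Y),\zeta_Q+\zeta X)}{\zeta\,G_X(z,\zeta)}=H_0+H_1X+H_2X^2+\cdots.$$
As $Q\to\infty$, the value of $H_0$ tends to infinity, that of $H_1-1$ is eventually positive, and the others are bounded below. For large $Q$, Hensel's lemma thus applies in the ring of convergent series. Its hypotheses are finitely many strict inequalities, and the root it gives is $\iota(\zeta)$, by uniqueness of the formal root.

Divisorial valuations are dense among the real valuations of $F/\kappa$ (see \cite{BG}). So we can choose a $\Q$-valued divisorial $u_1$, trivial on $\kappa$ and close to $u_0$, for which \eqref{taylor} holds on a finite set. We include in this set the given elements, generators of $F$, a transcendence basis of $\kappa/k$, the $z_i$, and $\{z\}$.

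Let $u$ be the pull-back by $\iota$ of the Gauss extension of $u_1$. It agrees with $u_1$ on our set, and it is trivial on $\kappa$ by \eqref{taylor}. It is divisorial, being a nontrivial restriction of a divisorial valuation on a finite extension of $F(Y)$. Write $\dlog z=h\dlog t$, where $t_1$ is a uniformizer of $u$ and $t_2,\dots,t_m$ lift a separating transcendence basis of its residue field. Then $A_{\dlog z}(u)=u(h)$, and
$$\prod_i\frac{Y_i}{1+Y_i}=\iota(h)\det\Big(Y_i\frac{\partial\log\iota(t_j)}{\partial Y_i}\Big).$$
The determinant has nonnegative value, so $u(h)\leq m\rho$. Hence $A_\eta(u)\leq\sum u(z_i)-u(\{z\})+m\rho$, and we conclude by taking $\epsilon'$ small.
\end{proof}

\begin{lemma}\label{count}
Let $k_1$ be any field.
\begin{enumerate}
\item[i)] Let $U$ be a $k_1$-subspace of a finite product of finite extensions of $k_1(y_1,\dots,y_n)$, and let $M\geq0$ be an integer. Suppose that $U$ is spanned by vectors whose components satisfy equations $X^D+\sum a_iX^{D-i}=0$, with $a_i\in k_1[y]$ of degree at most $iM$ in each variable. Then $\dim U\leq(M+1)^n\dim_{k_1(y)}k_1(y)U$.
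\item[ii)] If a finite-dimensional space $W\ni1$ generates a field of transcendence degree $j$ over $k_1$, then $\dim W^s\geq2^{-j}\binom{s-1+j}{j}\dim W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $U_i=k_1(y_1,\dots,y_i)U$. Let $\deg_i$ be the maximum, over all components, of the extensions of the degree in $y_i$. Nonzero elements of $U_{i-1}$ satisfy $0\leq\deg_i\leq M$, the first inequality following from integrality by taking norms. For an integer $l$, the elements of $U_i$ with $\deg_i\leq l$ form a torsion-free module over the valuation ring of $k_1(y_1,\dots,y_i)$ at $y_i=\infty$. Its special fiber has dimension at most $\dim U_i$. Filtering by $l=0,\dots,M$ gives $\dim U_{i-1}\leq(M+1)\dim U_i$, and i) follows.

For ii) we may adjoin a variable to make $k_1$ infinite. Choose a Noether normalization $y_0,\dots,y_j\in W$ of $\bigoplus W^s$. By i), with $M=1$, the space $W/y_0$ has rank at least $2^{-j}\dim W$ over $k_1(y_1/y_0,\dots,y_j/y_0)$. Now multiply by the monomials of degree $s-1$ in the $y_i$.
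\end{proof}

Let $k\subset k_0\subset F$, with $F/k_0$ of transcendence degree $n\geq1$. Let $B=\bigcup B_\mu$ be a domain with fraction field $F$, with an increasing multiplicative filtration by finite-dimensional spaces over $B_0=k_0$. We put $B_\mu=B_{\lfloor\mu\rfloor}$ for real $\mu$, and $B_\mu=0$ for $\mu<0$. Assume that for some $\Gamma>0$ and $a\in\R$ the following hold.
\begin{enumerate}
\item[(G)] $\limsup_{\mu\to\infty}\mu^{-n}\dim B_\mu\leq\Gamma\beta^{-n}\dim B_{\beta-1}$ for all integers $\beta\geq1$.
\item[(C)] There are a top form $\eta_0\neq0$ and $\mu_0$ such that $\Ca^e(B_\mu\eta_0)\subset B_{(\mu+\mu_0)/q+a}\,\eta$ for all $\mu$ and $e$.
\end{enumerate}
Let $\beta_i$ be the least $\mu\geq0$ for which $k_0(B_\mu)$ has transcendence degree at least $i$ over $k_0$. Choose algebraically independent $y_i\in B_{\beta_i}$, for $1\leq i\leq n$.

\begin{proposition}\label{key}
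Suppose that $0\leq j<n$ and $\beta_j<\beta:=\beta_{j+1}$. Let $\kappa$ be the algebraic closure of $k_0(y_1,\dots,y_j)$ in $F$, so that $B_{\beta-1}\subset\kappa$. Put
$$a'=a+\sum_{i\leq j}\beta_i,\qquad\Gamma'=4^nn!\,\Gamma,\qquad\delta_0=\frac{\beta^{n-j}}{n!\,\Gamma'\beta_n^{n-j-1}}.$$
\begin{enumerate}
\item[i)] $\dim_\kappa\kappa B_\mu\leq\Gamma'(\mu/\beta)^{n-j}$ for $\mu\geq\beta_n$.
\item[ii)] $B_\mu$ spans $F$ over $k_0(y_1,\dots,y_n)$ if $\mu>a+\sum_{i\leq n}\beta_i$.
\item[iii)] If $h_i\in\kappa B_{\mu_i}$, then $\{h\}\in\kappa B_{a'+\sum\mu_i}$.
\item[iv)] Fix $\xi\in\kappa B\smallsetminus\kappa$, finitely many $h_l\in\kappa B_{\mu_l}$, and $\epsilon>0$. There is a $\Q$-valued divisorial valuation $u$ of $F/\kappa$ with
$$A_\eta(u)\leq a'+\epsilon,\qquad u(\xi)\leq-\delta_0/2,\qquad u(h_l)\geq-\mu_l-\epsilon.$$
\end{enumerate}
\end{proposition}

\begin{proof}
For i), put $W=B_{\beta-1}\subset\kappa$. We have
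$$\dim_\kappa(\kappa B_\mu)\cdot\dim W^{\lfloor\mu/\beta\rfloor}\leq\dim B_{2\mu}.$$
By (G) and Lemma~\ref{count} ii), $\dim_\kappa\kappa B_\mu\leq(2^{n+j}j!\,\Gamma+o(1))(\mu/\beta)^{n-j}$ as $\mu\to\infty$. Applying Lemma~\ref{count} ii) over $\kappa$ to the powers of a fixed $\kappa B_\mu$ gives i).

For ii), choose a basis $b_l\in B$ of $F$ over $k_0(y)$. Then $F$ is spanned over $k_0(y)^q$ by the spaces $k_0y^\alpha b_l$ with all $\alpha_i<q$. Apply the surjective map $h\mapsto\Ca^e(h\eta_0)/\eta$ with $e\gg0$, and use (C).

Next put $\kappa_0=k_0(y_1,\dots,y_j)$. It is spanned over $\kappa_0^q$ by elements of $B$ of degree at most $q\sum_{i\leq j}\beta_i$. As $\kappa/\kappa_0$ is finite, there are $b_0\neq0$ and $\mu'$ with $b_0\kappa\subset\kappa_0B_{\mu'}$. Hence (C) holds for the filtration $\kappa B_\mu$, with $a'$ and $b_0\eta_0$ in place of $a$ and $\eta_0$. Let $\deg$ be the degree function of this filtration, and put $\delta(h)=\lim\deg(h^s)/s\geq0$.

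If $h_i\in\kappa B$ and $dh\neq0$, there is $0\neq c\in k[h]$ with $c\,dh\in\kappa B\,b_0\eta_0$. Letting $e\to\infty$ in \eqref{split} shows that $\{h\}\in\kappa B$ and
\begin{equation}\label{bracket}
\deg\{h\}\leq a'+\sum\delta(h_i).
\end{equation}
This proves iii).

For iv), fix a nonzero bracket $J=\{z\}$ with $z_i\in B$. Complete $\xi$ to a transcendence basis over $\kappa$ by a subset $y'$ of $\{y_{j+1},\dots,y_n\}$, and put $b=\xi^sJ$. In the one-variable function field $F/\kappa(y')$, the degree of $b$ is at least $s-O(1)$. Count the products of monomials in $b,y'$ with the elements of a basis of $F/\kappa(b,y')$ taken in $B$. By i) we get $\delta(b)\geq(s-O(1))\delta_0$. Fix $s$ such that $\delta(b)-\delta(J)>s\delta_0/2$.

Consider the functions $\delta'\leq\delta$ on $\kappa B$ for which $\exp\delta'$ is a nonzero, power-multiplicative, non-archimedean ring seminorm, and which satisfy $\delta'(\{h\})\leq a'+\sum\delta'(h_i)$. By \eqref{bracket}, $\delta$ is one of them. If $\delta'(g)$ is finite, then
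$$\delta'_g(h)=\lim_{l\to\infty}\big(\delta'(g^lh)-l\delta'(g)\big)\leq\delta'(h)$$
is another one, because the bracket is linear over $p$-th powers. It satisfies $\delta'_g(gh)=\delta'(g)+\delta'_g(h)$. By Zorn's lemma there is a minimal $\delta'$ among those for which $\delta'(bh)=\delta(b)+\delta'(h)$ for all $h$. Minimality gives $\delta'_g=\delta'$ whenever $\delta'(g)$ is finite, so $u_0=-\delta'$ is a semivaluation.

Its kernel does not contain $J$. If it contains a polynomial $Q(z)$ over $k$, then it contains the brackets $J\,\partial Q/\partial z_i$, and hence the derivatives of $Q$. A nonzero $Q$ of least degree would therefore be a $p$-th power, which is impossible. As $F$ is algebraic over $k(z)$, the kernel is zero.

Thus $u_0$ is a valuation of $F$, trivial on $\kappa$, with $u_0\geq-\deg$ on $\kappa B$ and $u_0(\xi)<-\delta_0/2$. The inequality for brackets extends to $F$, by clearing denominators with $p$-th powers. We conclude by Lemma~\ref{approx}.
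\end{proof}

\section{Minima of log discrepancies over a discrete valuation ring}

A subset of $\Q^j$ is \emph{$N$-polyhedral} if it is the set of rational points of a union of polytopes, each with vertices in $\frac1N\Z^j$ and contained in a unit cube. Such a union is locally finite. The property is preserved by arbitrary unions and by coordinate projections. Given a datum over a base, we put
$$\Theta(w)=\max_lA_{\omega_l}(w).$$
By changing the forms, we may add to $\Theta$ any maximum of finitely many functions $w(f)$.

\begin{theorem}\label{poly}
For every $d$ there is $N$ with the following property. Consider a datum of degree at most $d$ over any base, and algebraically independent elements $x_1,\dots,x_j$ of degree at most $d$. Then the set $E$ of those $(s,\theta)\in\Q^j\times\Q$ for which there is a normalized divisorial $w$ with
$$x_1,\dots,x_j\text{ Gauss for }w,\qquad w(x_i)=s_i,\qquad\Theta(w)\leq\theta$$
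is $N$-polyhedral.
\end{theorem}

For $j=0$, the theorem implies that for every normalized divisorial $w$ there is another one, $w'$, with
\begin{equation}\label{round}
\Theta(w')\leq\lfloor N\Theta(w)\rfloor/N.
\end{equation}

Let $n\leq d$ be the transcendence degree. Complete the $x_i$ to a transcendence basis $x_1,\dots,x_n$ of bounded degree, put $K_i=K_0(x_1,\dots,x_i)$, and choose $e_1,\dots,e_D$ as in (B1). We begin with the case in which only finitely many valuations lie over each $s$.

\begin{lemma}\label{vertex}
Theorem~\ref{poly} holds when $j=n$.
\end{lemma}

\begin{proof}
Write $\omega_l=f_l^{-1}\ell\dlog x$, where $\ell\in\Hom_{K_n}(K,K_n)$ has bounded degree and the $f_l$ have polynomial coordinates of bounded degree. Let $v_s$ be the Gauss valuation of $K_n$ with weights $s$. Put $\nu_s(h)=\min_{w,l}w(hf_l)$, where $w$ runs over the extensions of $v_s$ to $K$. This is a norm on $K$ over $(K_n,v_s)$. By excellence, $K\otimes\widehat K_n=\prod\widehat K_w$. Thus (A1)--(A3) give
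\begin{equation}\label{dual}
\min_{w|v_s}\Theta(w)=\min_{h\in K^*}\psi_h(s),\qquad\psi_h(s)=v_s(\ell(h))-\nu_s(h).
\end{equation}
The minimum on the right is attained on a member of any orthogonal basis.

We claim that there is an orthogonal basis of bounded degree. Let $U_M$ be the $K_0$-span of the $x^\alpha e_i$ with all exponents at most $M$. The norm extends to a norm on $U_M\otimes\widehat K_0\subset K\otimes\widehat K_n$. Hence $\gr U_M$ has rank $D(M+1)^n$ over $\gr K_0$.

Send $h$ to the classes of the $hf_l$ in degree $\nu_s(h)$ in the rings $\gr_wK$. This embeds $\gr_{\nu_s}K$ in $\prod_{w,l}\gr_wK$. For $h\in U_M$, the $i$-th coefficient of the characteristic polynomial of $hf_l$ has degree at most $i(M+C)$ in each variable, with $C$ bounded. Take initial forms of these equations, pass to fraction fields, and apply Lemma~\ref{count} i). It follows that $\gr U_M$ spans a module of rank at least $D(M+1)^n/(M+C+1)^n$ over $\gr K_n$. This exceeds $D-1$ for a bounded $M$, which proves the claim.

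By \eqref{dual}, $E$ is the union of the epigraphs of the $\psi_h$ with $h\in U_M$. The Newton polygons of the characteristic polynomials show that $\psi_h$ is continuous and piecewise affine. Its slopes lie in a fixed finite subset of $\Q^n$, and its constant terms lie in $\frac1{D!}\Z$. So $E$ is a union of closed cells of the arrangement $\{\langle\gamma,(s,\theta)\rangle\in\Z\}$, where $\gamma$ runs over a fixed finite set of integer vectors containing the coordinate vectors. The vertices have bounded denominators.
\end{proof}

For $0\leq i<n$, we call $w$ \emph{rigid at $i$} in either of two cases. The first is that $x_{i+1}$ is Gauss over $K_i$. The second is that there is $\phi\in K_i[x_{i+1}]$, Gauss over $K_i$, for which no divisorial $w'$ satisfies
\begin{equation}\label{outer}
\begin{gathered}
w'|_{K_i}=w|_{K_i},\qquad\phi\text{ is Gauss for $w'$ over }K_i,\\
\Theta(w')\leq\Theta(w),\qquad w'(\phi)<w(\phi).
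\end{gathered}
\end{equation}
Let $\gamma_i(w)$ be the least $M\geq1$ for which there are $i$ polynomials in $x_1,\dots,x_i$, of degree at most $M$, that are Gauss for $w$. Let $V_M$ be the degree filtration on $\bigoplus K_0[x]e_i$. Here $e_2,\dots,e_D$ are given a bounded positive degree that makes the filtration multiplicative.

\begin{lemma}\label{gap}
Assume Theorem~\ref{poly} in transcendence degree less than $n$. There is $\Lambda$, depending only on $d$, such that if $w$ is rigid at all $i\geq i_0$, then $V_{\Lambda\gamma_{i_0}(w)}$ contains $n$ elements that are Gauss for $w$.
\end{lemma}

\begin{proof}
Rescale $w$ to have value group $\Z$, and take its Gauss extension to $K(T)$ with $w(T)=1$. In this proof we work over the base $O'\subset K_0(T)$, which has uniformizer $T$. Let $F$ and $F_i$ be the residue fields of $K(T)$ and $K_i(T)$. Let $B_M\subset F$ be the $F_0$-span of the $\bar h$ with $h\in V_M$. Elements of $K$ are Gauss exactly when their classes are algebraically independent over $F_0$, so we need to bound $\beta_n$. Since
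$$\binom{M+n}{n}\leq\dim B_M\leq D\binom{M+n}{n},$$
condition (G) holds with $\Gamma=D$.

To check (C), put $V_M'=V_M\otimes K_0(T)$ and consider the Rees algebra $\bigoplus V'_MZ^M$. It is finite and free over $K_0(T)[Z,Zx]$. By (B1), there are a form $\omega$ and a bounded $C$ such that its dualizing module lies in $\bigoplus V'_{M+C}Z^M\omega\wedge\dlog Z$, and each $\omega_l/\omega$ is a quotient of two elements of $V'_C$. We normalize $\omega$ so that $A_\omega(w)=0$, and put $\eta=\bar\omega$.

Take an $O'$-subalgebra generated by $Z$ and finitely many $hZ^M$, with $h\in V'_M$ and $w(h)\geq0$, and let $\cA$ be its normalization. With enough generators, $\cA[1/T]$ is the normalization of the Rees algebra, and the Gauss extension of $w$ with $w(Z)=0$ is centered at a prime of height one. The residues of $T^{-1}\omega_\cA$ then lie in $\bigoplus B_{M+C}Z^M\eta\wedge\dlog Z$.

Choose a separating transcendence basis $h$ of $F/k$ in some $B_{M_0}$, and put $\eta_0=dh$. The wedge product of the $d(h_iZ^{M_0})$ and $dZ$ is $Z^{\mu_0}\eta_0\wedge\dlog Z$, with $\mu_0=mM_0+1$. Multiply it by an element of $B_MZ^M$, enlarging $\cA$ if necessary, and by the least power of $Z$ that makes the exponent divisible by $q$. Lemma~\ref{lift} now gives (C), with $a=C+1$.

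Put $\gamma=\max(\gamma_{i_0}(w),C)$. We claim that if $\beta_{j+1}>\max(\gamma,\beta_j)$, then
\begin{equation}\label{nogap}
\delta_0\leq2N(a'+1).
\end{equation}
Here we use the notation of Proposition~\ref{key}, and $N$ is a bounded integer for which \eqref{round} holds for all the data $K(T)/K_i(T)$ with $i\geq1$.

Suppose that \eqref{nogap} fails. We have $F_{i_0}\subset\kappa$. Let $i\geq i_0$ be maximal with $F_i\subset\kappa$, so that $i<n$. As $\bar x_{i+1}\in B_1\subset\kappa$, maximality implies that $x_{i+1}$ is not Gauss over $K_i$. Let $\phi$ be the polynomial given by rigidity at $i$.

Choose $\psi\in K_i(T)[x_{i+1}]$ of least degree such that $\xi=\bar\psi$ is transcendental over $F_i$. In a $\psi$-adic expansion the coefficients have classes algebraic over $F_i$, so the terms of least value cannot cancel. Hence $F_{i+1}=\kappa_1(\xi)$ with $\kappa_1$ algebraic over $F_i$, and $\bar\phi$ is a nonconstant polynomial in $\kappa_1[\xi]$. Clearing denominators in $\psi$ shows that $\xi\in\kappa B\smallsetminus\kappa$.

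Proposition~\ref{key} iv) gives $u$, trivial on $\kappa$, with $u(\xi)<0$ and $A_\eta(u)<|u(\xi)|/N$. Rescale so that $u(\xi)=-1$, and apply Lemma~\ref{move} with $t=1/Q$ for a large integer $Q$. Then $w_t=w$ on $K_i(T)$, the polynomial $\phi$ remains Gauss, and its value decreases. The classes of the $\omega_l/\omega$ lie in $\kappa$, so
$$\Theta(w_t)<\Theta(w)+\frac1{NQ}.$$

The value group of $w_t$ on $K_{i+1}(T)$ is $\frac1Q\Z$. Use this valued field as a base. By (A1) and \eqref{round}, we can replace $w_t$ by a valuation $w'$, with the same restriction to $K_{i+1}(T)$, such that $\Theta(w')\leq\lfloor NQ\,\Theta(w_t)\rfloor/NQ$. Since $\Theta(w)\in\Z$, we get $\Theta(w')\leq\Theta(w)$. The restriction of $w'$ to $K$ satisfies \eqref{outer}, a contradiction.

Thus for each $j<n$, either $\beta_{j+1}\leq\max(\gamma,\beta_j)$, or
$$\beta_{j+1}\leq C'(\beta_n/\beta_{j+1})^{n-j-1}\max(\gamma,\beta_j)$$
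with $C'$ bounded. Descending induction on $j$ bounds $\beta_n/\max(\gamma,\beta_j)$, and the case $j=0$ is the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{poly}]
We use induction on $n$, the case $n=0$ being covered by Lemma~\ref{vertex}. We first show that for every $w$ and $i_0$ there is a valuation with the same restriction to $K_{i_0}$, and no larger $\Theta$, that is rigid at all $i\geq i_0$. This is vacuous for $i_0=n$, and we argue by descending induction.

Choose $\phi\in K_0[x_1,\dots,x_{i_0+1}]$ that is Gauss for $w$ over $K_{i_0}$. Let $\Sigma$ be the set of $w'$ satisfying the first three conditions in \eqref{outer}, with $i=i_0$. By induction, each member of $\Sigma$ can be made rigid at all $i>i_0$ without changing it on $K_{i_0+1}$. If $w'(\phi)$ is unbounded below on $\Sigma$, then for some $w'$ the leading term of $\phi$ dominates the others. In that case $x_{i_0+1}$ is Gauss over $K_{i_0}$, and we are done.

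Otherwise it suffices to show that $w'(\phi)$ attains its infimum on $\Sigma$. The numbers $\gamma_{i_0+1}(w')$ are bounded on $\Sigma$. By Lemma~\ref{gap} there is $M$ with the following property: if $w'\in\Sigma$ is rigid at all $i>i_0$, then $\phi$ extends to a transcendence basis of $K/K_{i_0}$, contained in $V_M$, that is Gauss for $w'$. Apply Lemma~\ref{vertex} over $K_{i_0}$ to all such bases, project, and fix $\theta=\Theta(w)$. We see that $\{w'(\phi)\mid w'\in\Sigma\}$ is the set of rational points of a locally finite union of closed intervals with rational endpoints. So the infimum is attained.

Now suppose that $w$ realizes a point of $E$. Without changing it on $K_j$, we may assume that it is rigid at all $i\geq j$. Since $\gamma_j(w)=1$, Lemma~\ref{gap} extends $x_1,\dots,x_j$ to a transcendence basis in $V_\Lambda$ that is Gauss for $w$. Hence $E$ is a union of coordinate projections of the sets in Lemma~\ref{vertex}, for transcendence bases of bounded degree.
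\end{proof}

\section{Log canonical thresholds on regular local rings}

Fix $n$ and positive real exponents $c_1,\dots,c_r$. All $\R$-ideals in the next two statements have these exponents and live on regular local rings of dimension $n$. Their thresholds are at most $\lambda_0=n/\min c_l$.

\begin{theorem}\label{limit}
If a sequence of thresholds $\lambda_i$ converges to $\lambda$, then $\lambda_i\geq\lambda$ for $i\gg0$. If the $c_l$ are rational, then so is $\lambda$.
\end{theorem}

We first choose a good valuation computing each threshold. Let $b_0\geq\max(2,\lambda_0\max c_l)$ be an integer, and put $b=2b_0+1$.

\begin{proposition}\label{choice}
Suppose that $R$ has residue characteristic $p>0$ and that the $\fra_l$ are $\frm$-primary. Then $\lct(\fra)$ is computed by a divisorial valuation.

Moreover, $(R,\fra)$ can be replaced by another such pair, with the same threshold, for which $R$ is flat and essentially of finite type over a Cohen ring $O$ with the same residue field, and which has a divisorial valuation $v$ and Gauss elements $g_1,\dots,g_{n-1}\in R$ with these properties:
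\begin{enumerate}
\item[i)] $v$ computes $\lct(\fra)$, and $v(p)\leq b\sum v(\fra_l)$.
\item[ii)] Let $w$ be a divisorial valuation of $R$ with $A(w)\leq A(v)$, which agrees with $v$ on $p$, on the $\fra_l$, and on $g_1,\dots,g_{j-1}$. If $g\in R$ and $g_1,\dots,g_{j-1},g$ are Gauss for $w$, then $w(g)\geq v(g_j)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\widehat R=R_f$, and lift each $\fra_l$ to an ideal of $O[x]$ between $(x)^L$ and $(x)$. The threshold can be computed using only valuations with $A(v)\leq\lambda_0v(\fra)$. Apply Lemma~\ref{transfer} to these, with $\rho=b_0\sum v(\fra_l)$. It shows that changing $f$ by an element of $(\fra_1\cdots\fra_r)^b$ preserves the threshold, and also the existence of a valuation computing it. So we may assume that $f$ is a polynomial that is nonzero modulo $p$, and that $R$ is the local ring of $O[x]/(p-f)$ at the origin.

Let $K$ be its fraction field and $\lambda=\lct(\fra)$. If $\omega_R$ generates $\omega_{R/O}$, then $A=A_{p\omega_R}$, and we use this to define $A$ on all divisorial valuations of $K/K_0$. Let $\mathcal V$ be the set of normalized divisorial valuations of $R$ with $A(w)\leq2\lambda w(\fra)$. On $\mathcal V$ we have $w(\fra_l)\leq L$, so $A$ is bounded above. By \eqref{izumi}, applied to $p$, it is also bounded away from zero. Hence the vectors $(w(\fra_l))_l$ lie in a rational polytope $P\subset\R^r_{\geq0}\smallsetminus\{0\}$.

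Choose a transcendence basis $z$ of $K/K_0$. By (A1)--(A3), $A_{\dlog z}\geq0$ everywhere. By \eqref{izumi}, there is an integer $C_0$ with $A_{\dlog z}-C_0\leq A$ on $\mathcal V$. Adjoin variables $T_1,\dots,T_r$, and for a large integer $C_1$ put
$$\Theta(w)=\max\big(A(w),A_{\dlog z}(w)-C_0\big)+C_1\sum_l\max\big(0,w(T_l)-w(\fra_l)\big).$$
If $w$ is normalized and the $T_l$ are Gauss with weights $\rho\in P$, then $\Theta(w)\geq\lambda\sum c_l\rho_l$. Equality forces $w|_K$ to be centered at $\frm$, to compute $\lambda$, and to satisfy $w(\fra_l)=\rho_l$. Indeed, if $w$ is centered at $\frm$ this follows from $A(w)\geq\lambda w(\fra)$. If it is not, then all $w(\fra_l)\leq0$, so $\Theta(w)\geq C_1\sum\rho_l-C_0$.

Gauss extensions of members of $\mathcal V$ come arbitrarily close to equality. By Theorem~\ref{poly}, equality is attained. This gives a valuation $v$ computing $\lambda$.

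Put $\sigma=\sum v(\fra_l)$, and suppose that $v(p)=v(f)>b\sigma$. Choose $h\in\fra_1\cdots\fra_r$ with $v(h)=\sigma$, and put $f'=f+h^b$. Use Lemma~\ref{transfer} to transfer $v$ first to $R_0$, where $f'$ gets the value $b\sigma$, and then to $R_{f'}$. The resulting valuation computes $\lambda$, and gives $p=f'$ the value $b\sigma$. We may therefore assume i).

Normalize $v$, and let $\mathcal M$ be the set of normalized valuations that compute $\lambda$ and agree with $v$ on the $\fra_l$. Choose successively $g_1,g_2,\dots$ as follows. Minimize $w(g_j)$ over all $w\in\mathcal M$ and $g_j\in R$ such that $g_1,\dots,g_j$ are Gauss and the earlier $g_i$ have the values already fixed.

These minima exist. Indeed, $w(\frm)\geq v(\fra_1)/L$ on $\mathcal M$, so an element of bounded value has the same initial form as a polynomial of bounded degree. Apply Theorem~\ref{poly} to $\Theta$ and $T_1,\dots,T_r,g_1,\dots,g_j$, for all such polynomials $g_j$, and fix all coordinates but $w(g_j)$. The attainable values are the rational points of a locally finite union of closed intervals with rational endpoints. The valuation obtained at the last step satisfies i) and ii).
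\end{proof}

\begin{proof}[Proof of Theorem~\ref{limit}]
We may assume that $\lambda>0$, and it suffices to prove the assertions along a subsequence of any given subsequence. In residue characteristic zero they are known \cite{dFM,dFEM2}, so we assume that all residue characteristics are positive. If we replace $\fra_l$ by $\fra_l+\frm^L$, the thresholds decrease to the original one as $L\to\infty$. We may thus assume that all the ideals are $\frm$-primary, and that for each $i$ we have $R$, $v$ and $g_1,\dots,g_{n-1}$ as in Proposition~\ref{choice}. We omit the index $i$. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $i\to\infty$.

\smallskip
\noindent\emph{The graded ring.}
Rescale $v$ to have value group $\Z$, and extend it to $K(T)$ with $T$ Gauss of value $1$. The residue field $F$ is the fraction field of $B=\gr_vR$. Let $B_\mu$ be the part of degree at most $\mu$. Let $\eta=\bar\omega$ for $\omega=p\omega_R\wedge\dlog T$. This form is homogeneous of degree $A(v)$.

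Let $I_\mu\subset R$ be the valuation ideals. Since $I_\beta^s\subset I_{s\beta}$, Lech's inequality $e(I_\beta)\leq n!\,\operatorname{length}(R/I_\beta)$ from \cite{Lech} gives (G), with $\Gamma=1$.

Let $\cA$ be the normalization of an $R[T]$-algebra generated by finitely many $h/T^{v(h)}$, with $h\in R$. With enough generators, $v$ is centered at a prime of height one. As $\cA[1/T]=R[T^{\pm1}]$, the residues of $T^{-1}\omega_\cA$ lie in $B\eta$. Take $\eta_0=dh$ for a homogeneous separating transcendence basis $h$ in $B$. Lemma~\ref{lift} gives $\Ca^e(B\eta_0)\subset B\eta$. Comparing degrees, we obtain (C) with $a=-A(v)$. In particular $A(v)\leq n\beta_n$, by Proposition~\ref{key} ii).

Recall that $\beta_0=0$. After passing to a subsequence, there is $j<n$ such that for $\beta=\beta_{j+1}$ we have
$$\beta_j=o(\beta),\qquad\beta_n=O(\beta).$$
We apply Proposition~\ref{key} with this $j$. Thus $a'=-A(v)+o(\beta)$, and $\beta/\delta_0$ is bounded.

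\smallskip
\noindent\emph{Boundedness over $\kappa$.}
We claim that $(F/\kappa,\eta)$ is a datum of bounded degree, in which the elements of $\kappa B_{O(\beta)}$ have bounded degree. By part i) of the proposition and a count of monomials, each such element satisfies a relation of bounded degree with $y_{j+1},\dots,y_n$ over $\kappa$. By parts i) and ii), boundedly many of them generate $F$. So (B3) applies.

To bound $\eta$, choose a separating transcendence basis $h$ of $F/k$ among these generators and a separating transcendence basis of $\kappa/k$. By the conormal sequence, $dh$ is a Poincar\'e residue times a minor of the matrix of derivatives of the equations. The derivatives are taken with respect to the coordinates and the basis of $\kappa$, so this minor has bounded degree. By part iii), $dh/\eta\in\kappa B_{O(\beta)}$. This proves the claim.

Consequently, if $\xi\in\kappa B_{O(\beta)}\smallsetminus\kappa$, then Theorem~\ref{poly} applies over the base $\kappa[1/\xi]_{(1/\xi)}$, with $N$ independent of $i$.

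\smallskip
\noindent\emph{The ratio $A(v)/\beta$ is bounded away from zero.}
Suppose instead that $A(v)=o(\beta)$ along a subsequence. Then the $v(\fra_l)$ are $o(\beta)$, and so is $v(p)$, by Proposition~\ref{choice} i). Hence $\kappa$ contains $\bar p$, as well as the classes of the elements of $\fra_l$ of least value. In particular $j\geq1$, and $\kappa$ has transcendence degree $j-1$ over $k_0(\bar p)$. Taking $w=v$ in Proposition~\ref{choice} ii) shows that $\bar g_1,\dots,\bar g_{j-1}\in\kappa$ and $v(g_j)=\beta$.

Apply Proposition~\ref{key} iv) to $\xi=\bar g_j\notin\kappa$. After rescaling, we get $u$, trivial on $\kappa$, with $u(\xi)=-1$ and $A_\eta(u)\leq o(1)$. By \eqref{round}, for $i\gg0$ there is such a $u$ with $A_\eta(u)\leq0$. Now apply Lemma~\ref{move}, with $K'=K_0(T,g_1,\dots,g_{j-1})$, and restrict to $K$. The resulting valuation $v_t$ of $R$ agrees with $v$ on $p$, on the $\fra_l$, and on $g_1,\dots,g_{j-1}$. It has $A(v_t)\leq A(v)$, the elements $g_1,\dots,g_j$ remain Gauss, and $v_t(g_j)<v(g_j)$. This contradicts Proposition~\ref{choice} ii).

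\smallskip
\noindent\emph{Conclusion.}
Let $J_l\subset B$ be the space of initial forms of degree $v(\fra_l)$ of elements of $\fra_l$. This degree is $O(\beta)$. Since $v$ computes $\lambda_i$, Lemma~\ref{move} gives
\begin{equation}\label{tangent}
A_\eta(u)\geq\lambda_i\sum c_lu(J_l)
\end{equation}
for every $\Q$-valued divisorial valuation $u$ of $F/\kappa$.

On the other hand, Proposition~\ref{key} iv) provides $u$ with $A_\eta(u)\leq-A(v)+o(\beta)$ and $u(J_l)\geq-v(\fra_l)-o(\beta)$. Put $\sigma_l=\max(0,-u(J_l))$. The previous step and the equality $A(v)=\lambda_iv(\fra)$ give $A_\eta(u)<0$ and
\begin{equation}\label{almost}
A_\eta(u)\leq-(\lambda-o(1))\sum c_l\sigma_l.
\end{equation}
By \eqref{tangent}, $\sigma\neq0$. Rescale $u$ so that $\max\sigma_l=1$, and choose $\xi$ in one of the $J_l$ with $u(\xi)=-1$.

Over the base $\kappa[1/\xi]_{(1/\xi)}$, adjoin variables $T_1,\dots,T_r$ to $F$, and put
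$$\Theta(u')=A_\eta(u')+b_0\sum_l\max\big(0,-u'(T_l)-u'(J_l)\big).$$
This comes from a datum of bounded degree, because $\kappa J_l$ has bounded dimension. Let $E_i$ be the set attached to it and to $T_1,\dots,T_r$ by Theorem~\ref{poly}. It is $N$-polyhedral with $N$ independent of $i$. By \eqref{tangent} and the choice of $b_0$,
\begin{equation}\label{halfspace}
\theta+\lambda_i\sum c_ls_l\geq0\quad\text{for all }(s,\theta)\in E_i.
\end{equation}

The points $(\sigma,A_\eta(u))\in E_i$ stay in a bounded set. After passing to a subsequence, they lie in one fixed rational polytope $\Pi$, whose rational points belong to every $E_i$, and they converge. By \eqref{almost}, the limit $(s,\theta)\in\Pi$ satisfies $\sum c_ls_l>0$ and $\theta+\lambda\sum c_ls_l\leq0$. Together with \eqref{halfspace}, this gives $\lambda_i\geq\lambda$.

Finally, the linear function $\theta+\lambda\sum c_ls_l$ is nonnegative on $\Pi$ and vanishes at the limit point. It therefore vanishes at a vertex with $\sum c_ls_l>0$. If the $c_l$ are rational, it follows that $\lambda$ is rational.
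\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that thresholds $\lambda_i$ increase strictly to $\lambda$. The sum of the exponents of the $i$-th $\R$-ideal is at most $n/\lambda_1$, and $I$ has a least element. So we may assume that the number of factors is constant, and that the exponents $c_{i,l}$ are nondecreasing in $i$, with limits $c_l$. Replacing $c_{i,l}$ by $c_l$ gives thresholds $\lambda_i'\leq\lambda_i<\lambda$ that still converge to $\lambda$. This contradicts Theorem~\ref{limit}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{mixed}]
If $c_i=\lct_{\frb_i}(\fra_i)$ increases strictly to $c$, then $c_i/c\leq\lct(\frb_i\fra_i^c)<1$. This contradicts Theorem~\ref{main} for $I=\{1,c\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rational}]
Apply Theorem~\ref{limit} with $r=1$ and $c_1=1$, using a constant sequence for the first assertion. The last assertion follows from Proposition~\ref{choice} in positive residue characteristic, and from resolution of singularities in residue characteristic zero.
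\end{proof}

\end{document}
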